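# Sampling and counting matchings in polylogarithmic parallel time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the matchings of any graph can be sampled almost uniformly, and counted approximately, in parallel time $O(\log^2 n)$ with polynomially many processors. The result allows polynomially bounded edge weights. It therefore gives RNC algorithms for perfect matchings whenever the ratio of near-perfect to perfect matchings is polynomial. This covers dense graphs, even tori, and regular strong expanders of every degree. It also gives RNC algorithms for the ferromagnetic Ising model on every graph, including at zero field. The algorithm exchanges alternating paths between matchings placed on a tree of logarithmic height. Its analysis rests on a dimension-free entropy inequality for one exchange.

## 1. Introduction

Let $G=(V,E)$ be a simple graph with $n$ vertices and positive edge weights $w$. For a matching $M$, put

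$$w(M)=\prod_{e\in M}w_e,\qquad Z_G(w)=\sum_M w(M),\qquad \mu_w(M)=\frac{w(M)}{Z_G(w)} .$$

For even $n$, let $Z_j$ be the total weight of the matchings that miss exactly $2j$ vertices. Thus $Z_0$ counts perfect matchings and $Z_1$ counts near-perfect matchings.

### Previous results

Jerrum and Sinclair [JS89] gave polynomial-time algorithms for sampling and approximately counting all matchings. Their method handles perfect matchings when $Z_1/Z_0$ is polynomial. They later approximated the ferromagnetic Ising partition function [JS93].

Ebrahimnejad, Nagda and Oveis Gharan [ENO21] studied $d$-regular *$\epsilon$-expanders*, in which every adjacency eigenvalue except the largest has absolute value at most $\epsilon d$. For $\epsilon\le1/11$ they proved $Z_1/Z_0\le n^{O(1+\log_{1/\epsilon}d)}$.

For sequential algorithms, the ratio condition is no longer needed. Jerrum, Sinclair and Vigoda [JSV04] removed it for bipartite graphs. OpenAI [O26] removed it for all graphs; see also the simplified proof by Liu and Meng [LM26].

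Much less is known about parallel algorithms. Mulmuley, Vazirani and Vazirani [MVV87] asked whether a random perfect matching can be generated in RNC, that is, in polylogarithmic time with polynomially many processors. Teng [T95] gave negative evidence; see [AGR24] for the history. The problem has remained open even for sampling from all matchings. To my knowledge, the best previous bounds are these.

- For matchings with a fixed edge weight $\lambda$ and maximum degree $\Delta$, depth $\widetilde O_\lambda(\Delta^4)$ is proved in [PAC26]. Miao and Yin [MY26] obtain depth $\widetilde O_\lambda(\min\{\Delta,|E|^{1/3},\sqrt n\})$ with near-linear work.
- For the ferromagnetic Ising model on general graphs, Chen, Guo, Zhang and Zou [CGZZ25] give an RNC sampler when the external fields are bounded away from zero.

### New results

We use the randomized CREW PRAM. Weights are rational, $s$ is the input length, and $W=2+\sum_e w_e$.

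**Theorem 1.** For every $G$, $w$ and $0<\delta<1/2$, the following can be done in parallel time $O(\log^2(sW/\delta))$.

1. Sample a matching from a law within total variation distance $\delta$ of $\mu_w$, using $(sW\log(2/\delta))^{O(1)}$ processors.
2. Estimate $Z_G(w)$ within a factor $e^{\pm\delta}$ with probability at least $3/4$, using $(sW/\delta)^{O(1)}$ processors.

All implied constants are absolute. There is no assumption on degrees or bipartiteness.

**Corollary 2 (perfect matchings).** Suppose $Z_0>0$ and a bound $R\ge\max(1,Z_1/Z_0)$ is given. Then Theorem 1 holds for sampling weighted perfect matchings and estimating $Z_0$, with $W$ replaced by $RW$. In particular, both problems are in RNC for the following unweighted graphs of even order:

- graphs of minimum degree at least $n/2$;
- tori of even side length, in every dimension;
- regular $1/11$-expanders of every degree.

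**Corollary 3 (Ising model).** Let $\pi(\sigma)\propto\prod_{uv\in E}(1+\theta_{uv}\sigma_u\sigma_v)$ on $\{\pm1\}^V$, with arbitrary rational $\theta_{uv}\in[0,1)$. One can sample $\pi$ within distance $\delta$, and estimate its normalizing constant within a factor $e^{\pm\delta}$ with probability at least $3/4$. Both take time $O(\log^2(s/\delta))$ on $(s/\delta)^{O(1)}$ processors.

Here $\theta_{uv}=\tanh J_{uv}$ for the usual couplings $J_{uv}\ge0$. Nonnegative external fields are covered by adding one extra vertex.

**Corollary 4 (all bipartite graphs, after preprocessing).** Let $G$ be any weighted bipartite graph with a perfect matching. There is a randomized polynomial-time preprocessing step that succeeds with probability at least $3/4$. After it succeeds, each weighted perfect-matching sample with error $\delta$ takes time $O(\log^2(s/\delta))$ on $(s\log(2/\delta))^{O(1)}$ processors.

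There are two limitations. The polynomial bounding the number of processors has large degree, which I have not optimized. Also, the question of [MVV87] remains open for arbitrary graphs with superpolynomial $Z_1/Z_0$.

### Sources of the method

Switching two matchings along a component of their union is classical [HL72]. As a Monte Carlo move, it is related to replica Monte Carlo [SW86] and to the crossover dynamics of [RSW92]. Cycle exchanges between replicas are also central to [O26, LM26]. We use the rectangle property of communication protocols, as in information complexity [BJKS04]. Step 2 of Lemma 6 is the standard Carleson embedding argument for martingales.

The new ingredient is Theorem 5. It allows a constant-factor change of all weights in one step, even though the two distributions may be almost mutually singular.

Throughout, $D(\cdot\|\cdot)$ denotes relative entropy. We use its chain rule, convexity, data processing, superadditivity against a product measure, and Pinsker's inequality.

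## 2. The algorithm

Fix $q=511/512$. Write $\mu=\mu_w$ and $\nu=\mu_{q^2w}$. Then $\nu(N)$ is proportional to $w(N)q^{-(n-2|N|)}$.

**The exchange.** Let $(M,N)$ be a pair of matchings. For a connected component $C$ of $(V,M\cup N)$, let $k_C$ be the number of vertices of $C$ unmatched by $N$. Independently for each $C$, interchange $M$ and $N$ on $C$ with probability $q^{k_C}$. Call the result $(M^+,N^+)$.

The exchange preserves $\mu\otimes\nu$. Indeed, the probability of starting at $(M,N)$ and switching exactly a set $\mathcal S$ of components is proportional to

$$w(M)w(N)\prod_{C\notin\mathcal S}(q^{-k_C}-1).$$

This expression is unchanged by switching $\mathcal S$, so detailed balance holds.

**The tree.** Let $L=256\lceil\log_2W\rceil$, so that $q^{2L}W\le1$. Take the complete 8-ary tree with leaves at level $0$ and root at level $L$. Each node holds a matching, initially empty. The target law at level $j$ is

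$$\mu_j=\mu_{q^{2(L-j)}w}.$$

In round $i=1,2,\dots$, all nodes at levels $j\equiv i\pmod2$ act in parallel:

- A leaf replaces its matching by a fresh sample from $\mu_0$.
- An internal node picks a uniformly random child and performs an exchange. Its own matching is $M$ and the child's is $N$.

These operations involve disjoint sets of nodes. After $O(\log(W/\delta))$ rounds, we output the root's matching.

The analysis rests on the following inequality, which allows arbitrary dependence between $M$ and $N$.

**Theorem 5 (exchange inequality).** Let $(M,N)$ have any law $\rho$, and let $\alpha$ be the law of $M$. Then

$$D(\operatorname{law}(M^+)\|\mu)\le D(\rho\|\alpha\otimes\nu)+\tfrac15D(\rho\|\mu\otimes\nu).$$

For example, an exchange with an independent exact sample from $\nu$ divides the relative entropy of $M$ by at least five.

## 3. A lemma about probability trees

Let $P,Q$ be strictly positive probability measures on the leaves of a finite rooted tree. Identify each node with the set of leaves below it. For a set $\mathcal A$ of internal nodes, define

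$$D_{\mathcal A}(P\|Q)=\sum_{t\in\mathcal A}\ \sum_{t'\text{ child of }t}P(t')\log\frac{P(t'\mid t)}{Q(t'\mid t)}.$$

Each node $t$ contributes a nonnegative amount. By the chain rule, the sum over all internal nodes is $D(P\|Q)$.

**Lemma 6.** Let $0<\gamma\le1/10$, and let $X$ be a function on the leaves with values in $[1,1+\gamma]$. Let $P',Q'$ be the probability measures proportional to $XP$ and $XQ$. For every $\mathcal A$,

$$D_{\mathcal A}(P'\|Q')\ge D_{\mathcal A}(P\|Q)-20\gamma D(P\|Q).$$

The error term does not depend on the depth of the tree.

**Proof.** Put $K=D(P\|Q)$ and

$$\phi(x,y)=x\log(x/y)-x+y.$$

This function is homogeneous of degree one and satisfies $\phi(x,y)\ge(\sqrt x-\sqrt y)^2$. Consequently

$$|x-y|\le\phi(x,y)+2\sqrt{x\,\phi(x,y)}.$$

For a tree edge $e=(t,t')$ from parent to child, put $x_e=P(t')$ and $y_e=P(t)Q(t'\mid t)$. Then $D_{\mathcal A}(P\|Q)$ is the sum of $\phi(x_e,y_e)$ over the edges with parent in $\mathcal A$. In particular, $\sum_e\phi(x_e,y_e)=K$.

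For a function $g$ on tree edges, write $\|g\|^2=\sum_e x_eg_e^2$. Cauchy–Schwarz gives

$$\sum_e|x_e-y_e|\,|g_e|\le K\max_e|g_e|+2\sqrt K\,\|g\|. \tag{1}$$

Define

$$\xi_t=\mathbb E_P[X\mid t],\qquad \zeta_t=\mathbb E_Q[X\mid t],\qquad u_t=\zeta_t-\xi_t.$$

Thus $|u_t|\le\gamma$, and $u$ vanishes at the leaves. On $e=(t,t')$, write $\Delta\xi=\xi_{t'}-\xi_t$, and define $\Delta\zeta$ and $\Delta u$ likewise. In a product such as $u\Delta\xi$, the factor $u$ is evaluated at the parent.

Let $t_0,t_1,\dots$ be the path from the root to a random leaf, held constant once it reaches the leaf.

*Step 1: a maximal bound for $u$.* Since $\sum_{\omega\in t}Q(\omega)(X(\omega)-\zeta_t)=0$,

$$P(t)|u_t|=\Big|\sum_{\omega\in t}(P-Q)(\omega)\,(X(\omega)-\zeta_t)\Big|\le\gamma\sum_{\omega\in t}|P-Q|(\omega).$$

The same bound holds for $Q(t)|u_t|$, by symmetry. Put $S=(P+Q)/2$ and $h=|P-Q|/(P+Q)$. Adding the two bounds gives $|u_t|\le2\gamma\,\mathbb E_S[h\mid t]$.

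We also have

$$\mathbb E_Sh^2=\tfrac12\sum_\omega\frac{(P-Q)^2}{P+Q}\le\sum_\omega(\sqrt P-\sqrt Q)^2\le K.$$

Now use $P\le2S$ and Doob's $L^2$ maximal inequality under $S$:

$$\mathbb E_P\max_i u_{t_i}^2\le2\cdot4\gamma^2\cdot4\,\mathbb E_Sh^2\le32\gamma^2K. \tag{2}$$

*Step 2: a bound for $u\Delta\xi$.* Let $m_i=\max_{j\le i}u_{t_j}^2$ and $m_{-1}=0$. Under $P$, the sequence $\xi_{t_i}$ is a martingale. Hence

$$
\begin{aligned}
\|u\Delta\xi\|^2
&\le\mathbb E_P\sum_i(m_i-m_{i-1})\sum_{j\ge i}(\xi_{t_{j+1}}-\xi_{t_j})^2\\
&=\mathbb E_P\sum_i(m_i-m_{i-1})\operatorname{Var}_P(X\mid t_i).
\end{aligned}
$$

Each variance is at most $\gamma^2/4$. By (2), the right side is at most $8\gamma^4K$, so

$$\|u\Delta\xi\|\le3\gamma^2\sqrt K. \tag{3}$$

*Step 3: a bound for $\Delta u$.* Telescoping $u^2$ along the path gives

$$\|\Delta u\|^2+2\sum_e x_e\,u\Delta u=-u_{t_0}^2\le0.$$

Over the edges leaving any fixed node, $\sum x_e\Delta\xi=0$ and $\sum y_e\Delta\zeta=0$. Therefore

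$$\sum_e x_e\,u\Delta u=\sum_e(x_e-y_e)\,u\Delta\zeta.$$

Apply (1) to $g=u\Delta\zeta=u\Delta\xi+u\Delta u$, which is bounded by $\gamma^2$. Using (3),

$$\|\Delta u\|^2\le2\gamma^2K+4\sqrt K\big(3\gamma^2\sqrt K+\gamma\|\Delta u\|\big).$$

Solving this quadratic inequality gives

$$\|\Delta u\|\le7\gamma\sqrt K. \tag{4}$$

*Step 4: comparing the entropies.* For $e=(t,t')$, put

$$r_e=\frac{\xi_t\zeta_{t'}}{\xi_{t'}\zeta_t},\qquad\text{so that}\qquad r_e-1=\frac{\xi_t\Delta u-u_t\Delta\xi}{\xi_{t'}\zeta_t}.$$

We have $|r_e-1|\le3\gamma$. By (3) and (4),

$$\|r-1\|\le(1+\gamma)\,7\gamma\sqrt K+3\gamma^2\sqrt K\le8\gamma\sqrt K.$$

So (1) gives $\sum_e|x_e-y_e|\,|r_e-1|\le19\gamma K$.

Since $P'(t)=P(t)\xi_t/\xi_{t_0}$ and $Q'(t)=Q(t)\zeta_t/\zeta_{t_0}$, homogeneity gives

$$D_{\mathcal A}(P'\|Q')=\sum_{e=(t,t'),\ t\in\mathcal A}\frac{\xi_{t'}}{\xi_{t_0}}\,\phi(x_e,r_ey_e).$$

Finally,

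$$\phi(x,ry)=\phi(x,y)+(y-x)(r-1)+x(r-1-\log r),$$

and the last term is nonnegative. Therefore

$$D_{\mathcal A}(P'\|Q')\ge\frac{D_{\mathcal A}(P\|Q)-19\gamma K}{1+\gamma}\ge D_{\mathcal A}(P\|Q)-20\gamma K.\qquad\square$$

## 4. Proof of the exchange inequality

By continuity, we may assume that $\rho$ has full support.

### 4.1 Revealing one component

Fix a vertex $v$. An *$M$-query* at a vertex asks for its partner in $M$, if it has one. An *$N$-query* does the same for $N$.

Initially only $v$ is discovered. While some discovered vertex has not received both queries, make the first outstanding query in a fixed order. Any partner returned becomes discovered. This procedure defines a finite decision tree, in which we keep only the possible answers.

A leaf is a triple $T=(U,A,B)$. Here $U$ is the vertex set of the component of $v$ in $M\cup N$, and $A,B$ are the restrictions of $M,N$ to $U$. Let $[A]$ be the set of matchings whose edges meeting $U$ are exactly $A$; this notation depends on $U$. The leaf $T$ is then the event $[A]\times[B]$.

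Every node is a product of a condition on $M$ and a condition on $N$. This gives the following.

> **Rectangle property.** Under a product law $\alpha\otimes\beta$, the transition probabilities at $M$-queries depend only on $\alpha$. Those at $N$-queries depend only on $\beta$.

Write $D_{\mathcal M}$ and $D_{\mathcal N}$ for the parts of relative entropy belonging to the two types of query. Thus $D=D_{\mathcal M}+D_{\mathcal N}$.

Let $P,Q,Q'$ be the laws of $T$ under $\rho$, $\mu\otimes\nu$ and $\nu\otimes\mu$, respectively. Put $k(A)=|U|-2|A|$, and define $k(B)$ likewise. The component is an isolated vertex, a common edge, an alternating path or an alternating cycle. Hence $0\le k(A),k(B)\le2$.

For every matching $A$ inside $U$,

$$\mu[A]=w(A)\frac{Z_{G-U}(w)}{Z_G(w)},\qquad 
\nu[A]=w(A)q^{-k(A)}\frac{q^{|U|}Z_{G-U}(q^2w)}{Z_G(q^2w)}. \tag{5}$$

It follows that

$$X(T):=\frac{Q'(T)}{Q(T)}=q^{k(B)-k(A)}\in[q^2,q^{-2}]. \tag{6}$$

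This bound holds however large the component is.

Let $p(T)=q^{k(B)}$ be the probability of switching the component. For a positive function $f$ on matchings with $\mathbb E_\mu f=1$, put

$$a(T)=\mathbb E_\mu\big[f\mid[A]\big],\qquad b(T)=\mathbb E_\mu\big[f\mid[B]\big].$$

**Lemma 7.**

$$\mathbb E_P[p\log b+(1-p)\log a]\le D_{\mathcal N}(P\|Q)+\tfrac15D(P\|Q).$$

**Proof.** Let $J$ be the left side, and let $K=D(P\|Q)$.

By (5), $Q(T)p(T)$ is unchanged when $A$ and $B$ are interchanged. Thus $\mathbb E_Q[pb]=\mathbb E_Q[pa]$, and

$$\mathbb E_Q[pb+(1-p)a]=\mathbb E_Qa=1.$$

The linear terms of $\phi$ therefore cancel in the first line below. The second line uses $\phi\ge0$, homogeneity, and $p/X=q^{k(A)}\ge q^2$:

$$
\begin{aligned}
K-J&=\sum_T\big(p\,\phi(P,bQ)+(1-p)\,\phi(P,aQ)\big)\\
&\ge\sum_T\frac pX\,\phi(XP,bQ')\ \ge\ q^2\sum_T\phi(XP,bQ').
\end{aligned}
$$

Write $XP=zP'$, where $P'$ is a probability measure and $z\ge q^2$. Observe that

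$$b(T)Q'(T)=\nu[A]\cdot(f\mu)[B].$$

So $bQ'$ is also a probability measure, namely the law of $T$ under $\nu\otimes(f\mu)$. Hence

$$\sum_T\phi(zP',bQ')=zD(P'\|bQ')+\phi(z,1)\ge q^2D_{\mathcal M}(P'\|bQ').$$

By the rectangle property, $bQ'$ and $Q'$ have the same transition probabilities at $M$-queries. We conclude that

$$K-J\ge q^4D_{\mathcal M}(P'\|Q').$$

Apply Lemma 6 to $q^{-2}X$, with $\gamma=q^{-4}-1<0.008$. Since $q^4\ge1-\gamma$,

$$K-J\ge q^4\big(D_{\mathcal M}(P\|Q)-20\gamma K\big)\ge D_{\mathcal M}(P\|Q)-21\gamma K.$$

The lemma follows because $K-D_{\mathcal M}(P\|Q)=D_{\mathcal N}(P\|Q)$ and $21\gamma<1/5$. $\square$

### 4.2 Induction over components

We prove by induction on $|V|$ that

$$\mathbb E\log f(M^+)\le\log\mathbb E_\mu f+D(\rho\|\alpha\otimes\nu)+\tfrac15D(\rho\|\mu\otimes\nu) \tag{7}$$

for every positive $f$ and all full-support laws $\rho,\alpha$. In this statement, $\alpha$ need not be a marginal of $\rho$. The case $V=\varnothing$ is immediate.

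Normalize $\mathbb E_\mu f=1$ and reveal $T=(U,A,B)$. Let $\rho_T$ be the conditional law of $(M\setminus A,N\setminus B)$. Conditioning $\alpha\otimes\nu$ and $\mu\otimes\nu$ on $T$ gives product laws $\alpha_T\otimes\nu_T$ and $\mu_T\otimes\nu_T$ on $G-U$. Here $\mu_T$ and $\nu_T$ are the matching distributions of $G-U$ with weights $w$ and $q^2w$.

Given $T$, the coin for this component is independent of the remaining pair. The rest of the operation is exactly the exchange on $G-U$. Apply the induction hypothesis to $f(B\cup\cdot)$ if the component is switched, and to $f(A\cup\cdot)$ otherwise. These functions have $\mu_T$-means $b(T)$ and $a(T)$. Thus

$$
\begin{aligned}
\mathbb E\log f(M^+)\le{}&\mathbb E_P[p\log b+(1-p)\log a]\\
&+\mathbb E_PD(\rho_T\|\alpha_T\otimes\nu_T)+\tfrac15\mathbb E_PD(\rho_T\|\mu_T\otimes\nu_T).
\end{aligned}
$$

Let $Q_\alpha$ be the law of $T$ under $\alpha\otimes\nu$. The rectangle property gives

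$$D_{\mathcal N}(P\|Q)=D_{\mathcal N}(P\|Q_\alpha)\le D(P\|Q_\alpha).$$

By Lemma 7, the first term on the right is therefore at most $D(P\|Q_\alpha)+\frac15D(P\|Q)$. Two applications of the chain rule give (7).

Finally, take $\alpha$ to be the law of $M$, and $f$ to be the density of $M^+$ with respect to $\mu$. This density is positive because $\rho$ gives positive mass to every pair $(M,M)$. Then (7) is Theorem 5. $\square$

## 5. Proof of Theorem 1

### 5.1 One level of the tree

Consider a parent $M$ at level $j$ and its children $N_1,\dots,N_8$, with any joint law. Let $K$ be the relative entropy of this law with respect to $\mu_j\otimes\mu_{j-1}^{\otimes8}$. Let $\alpha$ be the law of $M$, and put

$$a=D(\alpha\|\mu_j),\qquad b_c=D(\operatorname{law}(M,N_c)\|\alpha\otimes\mu_{j-1}).$$

Superadditivity, conditional on $M$, gives $\sum_cb_c\le K-a$. The pair $(M,N_c)$ has relative entropy $a+b_c$ with respect to $\mu_j\otimes\mu_{j-1}$. By Theorem 5 and convexity, an exchange with a random child gives

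$$D(\operatorname{law}(M^+)\|\mu_j)\le\frac a5+\frac65\cdot\frac{K-a}8\le\frac K5. \tag{8}$$

The same bound holds for a whole level at once. Let $X_1,\dots,X_r$ be the states of the parent-and-children groups, and let $Y_1,\dots,Y_r$ be the new parent states. Given $X_{<c}$, the variable $Y_c$ is independent of $Y_{<c}$. The chain rule, convexity and (8) give

$$
\begin{aligned}
D(\operatorname{law}(Y)\|\mu_j^{\otimes r})
&\le\sum_c\mathbb E\,D(\operatorname{law}(Y_c\mid X_{<c})\|\mu_j)\\
&\le\tfrac15D\big(\operatorname{law}(X)\,\|\,(\mu_j\otimes\mu_{j-1}^{\otimes8})^{\otimes r}\big).
\end{aligned} \tag{9}
$$

### 5.2 The whole tree

Let $K_j(i)$ be the relative entropy, after round $i$, of the joint law of all matchings at levels at least $j$. The reference measure is the product of their target laws. Set $K_{L+1}(i)=0$.

The empty matching has probability at least $e^{-W}$ at every level. Hence $K_j(0)\le K_*:=8^{L+1}W$.

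Suppose $j\ge1$ and $j\equiv i\pmod2$. In round $i$, first perform the operations at level $j$, and apply (9) conditional on the levels above $j$. The operations at levels $j+2,j+4,\dots$ act only on levels above $j$ and preserve the reference measure. They therefore cannot increase $K_j$. Operations at lower levels do not affect it. Thus

$$
\begin{aligned}
K_j(i)&\le K_{j+1}(i-1)+\tfrac15\big(K_{j-1}(i-1)-K_{j+1}(i-1)\big)\\
&=\tfrac45K_{j+1}(i-1)+\tfrac15K_{j-1}(i-1).
\end{aligned}
$$

For even $i$, refreshing the leaves gives $K_0(i)\le K_1(i-1)$.

Since $\frac45\cdot\frac12+\frac15\cdot2=\frac45$, induction on $i$ yields

$$K_j(i)\le K_*\,2^{L-j}(4/5)^i\qquad\text{whenever }j\equiv i\pmod2.$$

Take $j=L$ and an even $i=O(\log(W/\delta))$ with $K_*(4/5)^i\le\delta^2/2$. By Pinsker's inequality, the root's law is within distance $\delta/2$ of $\mu_w$.

### 5.3 Implementation

The tree has $W^{O(1)}$ nodes. The union of two matchings has maximum degree two. Pointer jumping finds its components and their unmatched vertices in time $O(\log n)$. Each switching coin uses at most 18 fair bits. So one round takes time $O(\log n)$.

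The leaf weights $w'=q^{2L}w$ sum to at most one. To sample $\mu_0$, include each edge independently with probability $w'_e/(1+w'_e)$, and accept if the result is a matching. An accepted sample has law $\mu_0$. The acceptance probability is at least $\prod_e(1+w'_e)^{-1}\ge1/e$.

Generate all leaf samples in advance. For each, run $O(\log(W/\delta))$ trials in parallel, with probabilities rounded to $O(\log(sW/\delta))$ bits. Use the first accepted trial, or the empty matching if none is accepted. With suitable constants, the total error over all leaf samples is at most $\delta/2$.

The required rational arithmetic is in $\mathrm{NC}^2$. This proves part 1.

### 5.4 Counting

We use standard nonadaptive annealing. Put $c=n/(n+1)$, and choose $I=O(n\log(W/\delta))$ with $c^IW\le\delta/2$. Then $1\le Z_G(c^Iw)\le e^{\delta/2}$, and

$$\frac{Z_G(c^{i+1}w)}{Z_G(c^iw)}=\mathbb E_{M\sim\mu_{c^iw}}\,c^{|M|}\qquad(0\le i<I).$$

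The variable $c^{|M|}$ lies in $[e^{-1/2},1]$. Draw $(I/\delta)^{O(1)}$ independent samples for each ratio, all in parallel and with sufficiently small inverse-polynomial error. By Hoeffding's inequality, with probability at least $3/4$ every ratio is estimated within a factor $e^{\pm\delta/(2I)}$. The reciprocal of the product of the estimates is then within a factor $e^{\pm\delta}$ of $Z_G(w)$. $\square$

## 6. Proofs of the corollaries

### 6.1 Perfect matchings

The matching generating polynomial is real-rooted [HL72]. So $(Z_j)$ is log-concave, and $Z_j\le Z_0R^j$. Under the weights $2Rw$, a matching is therefore perfect with probability

$$\frac{Z_0}{\sum_jZ_j(2R)^{-j}}\ge\frac12.$$

To sample, run $O(\log(1/\delta))$ copies of the sampler in parallel and take the first perfect output. To count, estimate this probability and multiply it by an estimate of $Z_G(2Rw)/(2R)^{n/2}$.

The bound $Z_1/Z_0\le n^2$ holds for minimum degree at least $n/2$ [JS89] and for even tori [KRS96]. For expanders of growing degree, the bound of [ENO21] can be quasipolynomial. The next proposition makes it polynomial and completes the proof of Corollary 2.

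**Proposition 8.** Every $d$-regular $1/11$-expander of even order has $Z_0>0$ and $Z_1/Z_0\le n^{O(1)}$, uniformly in $d$.

**Proof.** The existence of a perfect matching, and the bound for $d<250$, follow from [ENO21]. For $d\ge250$, we refine their random-bipartition argument.

Fix a near-perfect matching $M$ missing $u$ and $v$. Let $\tau$ be the pairing of $V$ given by $M$ together with the pair $\{u,v\}$. Split each pair independently and uniformly between two sides $V_1,V_2$.

By Hoeffding's inequality, a given vertex has fewer than $d/3$ neighbours on some side with probability at most $2e^{-d/18}$. This event shares random choices with at most $2d^2$ such events, including itself. Since $4e\,d^2e^{-d/18}\le1$, the Lovász local lemma gives a split in which every vertex has at least $d/3$ neighbours on each side. Name the sides so that $u\in V_1$.

Consider the walk that moves to a uniform neighbour on the opposite side and then applies $\tau$. Let $p_i$ and $p'_i$ be its laws after $i$ steps from $u$ and from $v$. With $A_G$ the adjacency matrix,

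$$\|p_{i+1}\|_2^2\le9\|A_Gp_i/d\|_2^2\le\frac9n+\frac9{121}\|p_i\|_2^2,$$

and likewise for $p'_i$. For some $\ell=O(\log n)$, both squared norms are at most $10/n$. Expansion then gives

$$p_\ell^{\mathsf T}(A_G/d)\,p'_\ell\ge\frac1n-\frac{10}{11n}=\frac1{11n}.$$

Form a digraph on $V_1$ with an arc $a\to b$ whenever $a$ is adjacent to $\tau(b)$. Join a walk from $u$ to the reverse of a walk from $v$ by an edge of $G$. This gives a closed walk at $u$ in the digraph, of length $k=2\ell+1$. Each $\ell$-step walk has probability at most $(3/d)^\ell$. So there are at least $(d/3)^k/(11n)$ such closed walks.

Erase loops from each closed walk until a simple cycle through $u$ remains. A cycle with $j$ arcs arises from at most $2^kd^{k-j}$ walks: choose the surviving times, and then the erased steps. Such a cycle corresponds to an augmenting path for $M$ with $j$ edges outside $M$. Hence

$$\sum_{\text{augmenting paths with }j\le k}d^{-j}\ge\frac{6^{-k}}{11n}.$$

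Conversely, a perfect matching arises by augmentation along at most $nd^{j-1}$ paths with parameter $j$. Summing over $M$ gives $Z_1\,6^{-k}/(11n)\le knZ_0$. Since $k=O(\log n)$, the bound follows. $\square$

### 6.2 The Ising model

We use the even-subgraph expansion and Fisher's triangle construction [F66].

Add isolated vertices so that $n\ge4$, and regard absent edges as having $\theta_e=0$. Raise every $\theta_e$ smaller than $\delta/(10n^2)$ to that value. This changes each configuration's weight by a factor within $e^{\pm\delta/10}$. We may thus work on a complete graph with all $1/\theta_e$ polynomially bounded.

For $S\subseteq V$, let $Y_S$ be the sum of $\prod_{e\in F}\theta_e$ over the edge sets $F$ whose odd-degree vertices are exactly $S$. On any graph with weights in $[0,1]$,

$$Y_S=2^{-|V|}\sum_\sigma\prod_{v\in S}\sigma_v\prod_{uv}(1+\theta_{uv}\sigma_u\sigma_v)\le Y_\varnothing. \tag{10}$$

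The normalizing constant of $\pi$ is $2^nY_\varnothing$.

Replace each vertex by a cycle of length $n-1$ with edge weights one, attaching one original edge to each cycle vertex. The resulting graph is cubic. Every even subgraph of the old graph extends to it in exactly two ways, and all its even subgraphs arise in this way.

Next replace each vertex of the cubic graph by a triangle with edge weights one. Give each non-triangle edge $e$ the weight $1/\theta_e$. For a matching of this final graph, let $F$ be the set of non-triangle edges that it does not use.

This map is a bijection from perfect matchings to even subgraphs of the cubic graph. The matching has weight $\prod_{e\in F}\theta_e/\prod_e\theta_e$.

For matchings missing a fixed pair of vertices, the map is injective and has the same weight formula. The odd-degree vertices of $F$ correspond to the triangles containing exactly one missing vertex. By (10), the total weight of these matchings is at most $Z_0$. Thus $Z_1/Z_0=O(n^4)$. Corollary 2 now estimates $Y_\varnothing$ and samples a weighted even subgraph $F$ of the complete graph.

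To obtain spins, use the coupling of Grimmett and Janson [GJ09]. Add each edge outside $F$ independently with probability $\theta_e$, obtaining $H$. Give each component of $H$ an independent uniform sign. Connected components can be found in $\mathrm{NC}^2$.

If $H$ has $c$ components, it has $2^{|H|-n+c}$ even subgraphs. The probability of $\sigma$ is therefore proportional to

$$\sum_{H\subseteq\{uv:\ \sigma_u=\sigma_v\}}\ \prod_{e\in H}2\theta_e\prod_{e\notin H}(1-\theta_e)=\prod_{uv}(1+\theta_{uv}\sigma_u\sigma_v).$$

This proves Corollary 3. $\square$

### 6.3 Arbitrary bipartite graphs

We learn one weight $x_v>0$ per vertex, in the spirit of the hole weights of [JSV04]. Put $w'_{uv}=w_{uv}/(x_ux_v)$. This rescaling does not change the distribution on perfect matchings. By Theorem 1, it suffices to arrange that all $w'_e\le2048n^2$ and that a sample from $\mu_{w'}$ is perfect with probability at least $1/2$.

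Let $p_v$ be the probability under $\mu_{w'}$ that $v$ is unmatched. For $u,v$ on opposite sides,

$$Z_{G-u}(w')\,Z_{G-v}(w')\le Z_G(w')\,Z_{G-u-v}(w').$$

To see this, take a pair of matchings counted on the left and switch them along the component of $u$. By parity, that component does not contain $v$. This is a weight-preserving injection into the pairs counted on the right. Hence, for every edge $uv$,

$$w'_{uv}\,p_up_v\le\Pr[uv\in M]\le1. \tag{11}$$

Put $\kappa=1/(8n)$, and start with every $x_v=W$. Repeat the following step. Estimate all $p_v$ within additive error $\kappa/8$, and then:

- If some estimate is below $3\kappa/8$, double one such $x_v$.
- Otherwise, if some estimate exceeds $3\kappa$, halve one such $x_v$.
- Otherwise, stop.

Assume that the estimates are accurate. A halving occurs only when all $p_v\ge\kappa/4$. By (11), all weights therefore stay at most $32/\kappa^2=2048n^2$. Each step thus takes polynomial time. On termination, $\sum_vp_v\le25\kappa n/8<1/2$, as required.

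To bound the number of steps, define

$$F(x)=\sum_Mw(M)\prod_{v\text{ unmatched}}x_v,\qquad \Phi(x)=\log F(x)-\kappa\sum_v\log x_v.$$

Since $F(x)\ge\max(Z_0,\prod_vx_v)$, we have $\Phi(x)\ge(1-\kappa)\log Z_0$. This bound and the initial value of $\Phi$ both have magnitude polynomial in $s$.

A doubling has $p_v<\kappa/2$ and changes $\Phi$ by $\log(1+p_v)-\kappa\log2$. A halving has $p_v>2\kappa$ and changes $\Phi$ by $\log(1-p_v/2)+\kappa\log2$. Both changes are less than $-\kappa/6$, so there are polynomially many steps.

Use enough samples that all estimates are accurate with probability at least $3/4$. Abort if the step bound or the weight bound is exceeded. This proves Corollary 4. $\square$
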